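\documentclass[12pt]{amsart}

\usepackage{hyperref}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title{Products of values of an irreducible quadratic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an irreducible quadratic polynomial with integer coefficients and positive leading coefficient. We show that a positive rational number is a product of integer powers of values $F(n)$, with every $n$ as large as we please, unless a congruence prevents this. This solves Elliott's product representation problem for irreducible quadratic polynomials. We also prove a finer statement in the quadratic field defined by $F$.
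\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{sectintro}

A classical argument, going back to St{\o}rmer (see \cite{Tod49}), shows that every prime $p\equiv 1\pmod 4$ is a product of integer powers of numbers of the form $n^2+1$. Indeed, $p$ divides $n^2+1$ for some $0<n<p/2$, the cofactor is smaller than $p$, and one argues by induction. The same question can be asked of any polynomial or rational function.

Let $\Q^+$ be the multiplicative group of positive rationals. If $R\in\Q(x)$ is defined and positive at all integers $n\geq k$, let $\Gamma_k(R)$ be the subgroup of $\Q^+$ generated by the values $R(n)$ with $n\geq k$. Elliott \cite{Ell83,Ell85} began the systematic study of these groups and raised the following problem.

\begin{problem}[Product representation problem]
Determine the group $\Q^+/\Gamma_k(R)$. In particular, if $R$ is not a constant multiple of a perfect power, is this group the direct sum of a free abelian group and a finite group, and is it independent of $k$ for large $k$?
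\end{problem}

By duality, the problem asks which completely multiplicative functions are trivial on the values of $R$. In this form it is tied to K\'atai's sets of uniqueness \cite{Kat68,Wol78}.

Much is known when $R$ is built from linear factors. Elliott \cite{Ell83} proved that $\Gamma_k(R)=\Q^+$ if $R(x)=\prod_i(x+a_i)^{b_i}$, with distinct integers $a_i$ and with exponents $b_i$ having no common factor. In his monograph \cite{Ell85} he treated the nonconstant ratios
\[
R(x)=\frac{a_1x+b_1}{a_2x+b_2},
\]
and showed that $\Q^+/\Gamma_k(R)$ is then finitely generated. This group was later determined by Elliott and Kish \cite{EK17}.

We consider irreducible quadratic polynomials. Throughout the paper,
\[
F(x)=ax^2+bx+c\in\Z[x],\qquad a>0,\qquad \Delta=b^2-4ac\ \text{ is not a square}.
\]
For special $F$ there are elementary arguments such as the one above. In general, however, the cofactor of $p$ may be as large as about $ap/4$, so the induction breaks down when $a>4$. Polynomial identities place many squares in $\Gamma_k(F)$, but leave open which square classes occur. A related question, whether the Liouville function can be eventually constant on the values of $F$, has been answered for various families of quadratics by Borwein, Choi, and Ganguli \cite{BCG13}, Srinivasan \cite{Sri22}, and Ter\"av\"ainen \cite{Ter24}.

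Set $M=4a|\Delta|$. We call a prime $p\nmid M$ \emph{split} if $(\Delta/p)=1$ and \emph{inert} if $(\Delta/p)=-1$. For a rational number $r$, we write $r\equiv 1\pmod m$ if $r=u/v$ with $u\equiv v\pmod m$ and $(v,m)=1$. Our first result is a local-global principle.

\begin{theorem}\label{Main}
Suppose that $F(n)>0$ for all $n\geq k$. For $r\in\Q^+$ the following are equivalent.
\begin{enumerate}
\item We have $r\in\Gamma_k(F)$.
\item For every $m\geq 1$ there is a product $s$ of integer powers of values $F(n)$, $n\in\Z$, such that $r/s\equiv 1\pmod m$.
\item No inert prime occurs in $r$, and such a product $s$ exists for $m=8a|\Delta|$.
\end{enumerate}
Moreover, if these hold and $P$ is the largest prime occurring in $r\neq1$, then
\[
r=\prod_i F(n_i)^{\pm1}\qquad\text{with}\qquad k\leq n_i\leq CP^A,
\]
where $A$ and $C$ depend only on $F$ and $k$.
\end{theorem}

This answers both questions in the problem for $F$.

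\begin{corollary}\label{Structure}
The group $\Q^+/\Gamma_k(F)$ does not depend on $k$, and it is the direct sum of a free abelian group and a finite group.
\end{corollary}

\begin{example}
A positive rational $r$ is a product of integer powers of numbers $5n^2+1$ if and only if $r\equiv1\pmod 5$ and every odd prime occurring in $r$ is congruent to $1$, $3$, $7$, or $9$ modulo $20$. Necessity is clear. Conversely, if $2^e$ is the power of $2$ in such an $r$, then $r/6^e\equiv 1\pmod{20}$. The classes modulo $800$ that are congruent to $1$ modulo $20$ form a cyclic group generated by $21$. Since $6$ and $21$ are values of the polynomial, condition (3) holds.
\end{example}

We obtain Theorem \ref{Main} from a finer result in the field $K=\Q(\sqrt\Delta)$. Write $\bar z$ for the conjugate of $z\in K$ and $N(z)=z\bar z$ for its norm. Set $\omega=(b+\sqrt\Delta)/2$, so that
\begin{equation}\label{norm}
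N(an+\omega)=aF(n).
\end{equation}
Let $G$ be the group of all $z=x+y\omega\in K^\times$, with $x,y\in\Q$, such that
\begin{itemize}
\item the denominators of $(x-1)/M$ and $y/M$ are prime to $M$,
\item no inert prime occurs in $N(z)$, and
\item $z$ is positive in every real embedding of $K$.
\end{itemize}

\begin{theorem}\label{Field}
Fix $k\in\Z$. Every $z\in G$ can be written as
\[
z=\prod_i\frac{an_i+\omega}{am_i+\omega}\qquad\text{with integers}\qquad m_i,n_i\geq k.
\]
If $z=x+y\omega$ with $x,y\in\Z$, then we may take $m_i,n_i\leq C(|x|+|y|)^A$, where $A$ and $C$ depend only on $F$ and $k$.
\end{theorem}

As a consequence, a character of the ideals of $K$ can be recognized as a ray class character from its values on a single line.

\begin{corollary}\label{Rigidity}
Let $\psi$ be a homomorphism from the group of fractional ideals of $K$ to $\mathbb C^\times$. If $\psi$ takes the same value on the ideals $(an+\omega)$ for all large $n$, then $\psi$ agrees with a narrow ray class character modulo $M^2$ on all prime ideals lying above split primes.
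\end{corollary}

\begin{remark}
The moduli above are explicit, but the constant $C$ is not, because the proof uses Siegel's theorem.
\end{remark}

\begin{remark}
Our method is specific to degree two. It does not address the problem for irreducible polynomials of higher degree.
\end{remark}

The proof of Theorem \ref{Field} has two stages. First we represent almost all elements $x+y\omega$ of $G$ in a thin strip $|y|\leq x^\eta$, with a power saving in the number of exceptions. This rests on the classical correspondence between factorizations of quadratic values and unimodular matrices, which was used by Hooley \cite{Hoo63} (see also \cite{Bad25}). We then pass from the strip to all of $G$ by repeatedly multiplying and rounding. The guiding principle of this second stage, that a multiplicative function which is nearly always locally constant should be trivial, is familiar from work of Hildebrand \cite{Hil86} and of Matom\"aki and Radziwi{\l}{\l} \cite{MR16}. In our setting the power saving allows an elementary argument.

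Section \ref{sectprelim} sets up notation and collects the identities and the results on primes that we need. In Section \ref{sectmain} we derive Theorem \ref{Main} and both corollaries from Theorem \ref{Field}, which is proved in Section \ref{sectfield}.

\section{Preliminaries}\label{sectprelim}

\subsection{Notation and normalization}
Let $\OO=\Z[\omega]$, and let $\OO_K$ be the ring of integers of $K$. The index $[\OO_K:\OO]$ divides $\Delta$, so $M\OO_K\subseteq\OO$. We have $\omega+\bar\omega=b$ and $\omega\bar\omega=ac$, whence
\[
N(x+y\omega)=x^2+bxy+acy^2.
\]
For integers $x,y$, an inert prime divides this norm only if it divides both $x$ and $y$. In particular, no inert prime divides a value of $F$. On the other hand, $F$ has a root modulo any product of split primes, by Hensel's lemma and the Chinese Remainder Theorem.

The first condition in the definition of $G$ says that $z\in 1+M(\OO\otimes\Z_p)$ for each $p\mid M$. The group $G$ is closed under conjugation. If $z\in G\cap\OO$, then $N(z)$ is a product of split primes and is congruent to $1$ modulo $M$.

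Replacing $F(x)$ by $F(x+h)$ replaces $\omega$ by $\omega+ah$ and leaves $a$, $\Delta$, $\OO$, and $G$ unchanged. Taking $h\geq k$ large, we may therefore assume in the proof of Theorem \ref{Field} that
\begin{equation}\label{normalization}
b>0,\qquad c>0,\qquad k=0.
\end{equation}
We make this assumption in the rest of this section and in Section \ref{sectfield}. Let $H(Y)$ be the subgroup of $K^\times$ generated by the quotients $(an+\omega)/(am+\omega)$ with integers $0\leq m,n\leq Y$. Implied constants may depend on $F$ and $k$.

\subsection{Two identities}
The first identity lifts to $K$ a classical substitution used to factor polynomial values; compare \cite{Sch67}.

\begin{lemma}\label{Divisor}
Let $n,y\geq0$ be integers, let $d$ be a positive divisor of $F(n)$, and set $m=n+yF(n)/d$. Then
\[
\frac{d+y(an+\bar\omega)}{d}=\frac{am+\omega}{an+\omega}\in H(m).
\]
\end{lemma}
\begin{proof}
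Multiply the left side by $an+\omega$ and use \eqref{norm}.
\end{proof}

\begin{lemma}\label{Scalar}
If $d$ is a product of split primes and $d\equiv1\pmod M$, then $d\in H(Y)$ for some $Y\ll d^3$. In particular, this applies to $d=N(z)$ for any $z\in G\cap\OO$.
\end{lemma}
\begin{proof}
Choose $0\leq n<d$ with $d\mid F(n)$, and set $y=(d-1)/a$. Then
\[
w:=d+y(an+\bar\omega)=1+y\bigl(a(n+1)+\bar\omega\bigr).
\]
Lemma \ref{Divisor}, applied to these two expressions, shows that both $w/d$ and $w$ lie in $H(Y)$ for some $Y\ll d^3$.
\end{proof}

The second identity is the product formula
\begin{equation}\label{product}
(x+y\bar\omega)(x'+y'\omega)=(xx'+bx'y+acyy')+(xy'-x'y)\,\omega.
\end{equation}
If $x,y,x',y'$ are nonnegative integers with $xy'-x'y=1$ and $a\mid x'$, then the right side has the form $an+\omega$ with an integer $n\geq0$.

\subsection{Primes in progressions and the large sieve}
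Let $\pi(Q;q,l)$ count the primes $p\leq Q$ with $p\equiv l\pmod q$. We use the following quantitative form of Linnik's theorem, in which Siegel's theorem bounds the effect of a possible exceptional zero.

\begin{theorem}[{\cite[Chapter 18]{IK04}, \cite{TZ24}}]\label{Linnik}
There is an absolute constant $L\geq3$ with the following property. For every $\sigma>1$, all coprime integers $l$ and $q\geq2$, and all $Q\geq q^L$, we have
\[
\pi(Q;q,l)\gg_\sigma\frac{Q}{q^\sigma\log Q}.
\]
\end{theorem}

We also need a simple case of the arithmetic large sieve.

\begin{theorem}[{\cite[Theorem 7.14]{IK04}}]\label{Sieve}
Let $\mathcal T$ be a set of integers in an interval of length $T\geq1$. If $\mathcal T$ misses $\nu(p)$ residue classes modulo each prime $p\leq Q$, then
\[
\#\mathcal T\cdot\sum_{p\leq Q}\frac{\nu(p)}{p}\ll T+Q^2.
\]
\end{theorem}

\section{Proof of Theorem \ref{Main}}\label{sectmain}

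In this section we assume Theorem \ref{Field}. We first identify some norms from $G$.

\begin{lemma}\label{Norms}
Let $r\in\Q^+$ satisfy $r\equiv1\pmod{2M}$, and suppose that no inert prime occurs in $r$. Then $r=N(z)$ for some $z\in G$.
\end{lemma}
\begin{proof}
Let $\Sigma$ consist of the infinite place of $\Q$ and the primes dividing $M$. Since $4\mid M$, the number $r$ has a square root $\rho_p\in1+M\Z_p$ for each $p\mid M$. It also has a positive real square root $\rho_\infty$. So $r$ is a local norm from $K$ at every place in $\Sigma$. It is a local norm at split primes trivially, and at inert primes because it is a unit there. By the Hasse norm theorem, $r=N(z_0)$ for some $z_0\in K^\times$.

For $v\in\Sigma$, the element $\rho_v/z_0$ of $K\otimes\Q_v$ has norm $1$. By Hilbert's Theorem 90 it equals $\alpha_v/\bar\alpha_v$ for some invertible $\alpha_v$. By weak approximation we may choose $\alpha\in K^\times$ as close as we like to every $\alpha_v$. Then $z=z_0\alpha/\bar\alpha$ has norm $r$ and is close to $\rho_v$ for each $v\in\Sigma$. Hence $z\in G$.
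\end{proof}

\begin{proof}[Deduction of Theorem \ref{Main} from Theorem \ref{Field}]
Clearly (1) implies (2). Since no inert prime $p$ divides a value of $F$, taking $m=p$ shows that (2) implies (3).

Assume (3), and let $s$ be the given product. For $j\in\Z$, the quotient
\[
F\bigl(n+2Mj|F(n)|\bigr)/F(n)
\]
is an integer congruent to $1$ modulo $2M$. We may therefore replace each argument occurring in $s$ by one that is at least $k$, and so assume that $s\in\Gamma_k(F)$. Lemma \ref{Norms} gives $r/s=N(z)$ with $z\in G$. Taking norms in Theorem \ref{Field} and using \eqref{norm}, we find that $r/s\in\Gamma_k(F)$. This proves (1).

It remains to bound the arguments. Let $\Gamma(Y)$ be the group generated by the values $F(n)$ with $k\leq n\leq Y$. Let $h$ be the order of the narrow ray class group of $K$ modulo $M^2$. From each class that contains a prime ideal above a split prime, select one such ideal. Let $S$ be the finite set consisting of the rational primes below the selected ideals and the primes dividing $M$.

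Let $p$ be a split prime, let $\mathfrak p$ lie above it, and let $\mathfrak q$ be the selected ideal in the class of $\mathfrak p$, with norm $q\in S$. Then $\mathfrak p\mathfrak q^{h-1}$ has a totally positive generator $z\in1+M^2\OO_K$, and $z\in G\cap\OO$. If $K$ is real, we multiply $z$ by a suitable power of a fixed totally positive unit of infinite order in $1+M^2\OO_K$. In either case we can arrange that $|z|,|\bar z|\ll\sqrt p$, so the coordinates of $z$ are $O(\sqrt p)$. Theorem \ref{Field} now gives $pq^{h-1}\in\Gamma(Cp^A)$ for suitable $A$ and $C$.

Consequently any $r\in\Gamma_k(F)$ with largest prime $P$ can be written as $r_1r_2$, where $r_1\in\Gamma(CP^A)$ and $r_2$ is composed of primes in $S$. We have $r_2\in\Gamma_k(F)$. The elements of $\Gamma_k(F)$ composed of primes in $S$ form a finitely generated group, so after enlarging $C$ they all lie in $\Gamma(C)$. Hence $r\in\Gamma(CP^A)$.
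\end{proof}

\begin{proof}[Proof of Corollary \ref{Structure}]
Condition (2) does not involve $k$, which gives the first assertion. Let $\mathcal U$ be the group generated by the primes that are not inert. Then $\Gamma_k(F)\subseteq\mathcal U$, and $\Q^+/\Gamma_k(F)$ is the direct sum of $\mathcal U/\Gamma_k(F)$ and the free abelian group on the inert primes. By condition (3) with $s=1$, the group $\Gamma_k(F)$ contains a subgroup of finite index in the group generated by the split primes. So $\mathcal U/\Gamma_k(F)$ is finitely generated, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Rigidity}]
By Theorem \ref{Field}, $\psi$ is trivial on the ideals $(z)$ with $z\in G$. Let $I$ be the group generated by the prime ideals above split primes. Every ideal in the kernel of the map from $I$ to the narrow ray class group modulo $M^2$ has a generator in $G$. So the restriction of $\psi$ to $I$ is a character of the image of this map, and it extends to the whole ray class group.
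\end{proof}

\section{Proof of Theorem \ref{Field}}\label{sectfield}

We assume \eqref{normalization} throughout. The main ingredient is the following estimate, which we prove at the end of the section.

\begin{theorem}\label{Strip}
There is a constant $0<\eta<1/10$ such that, for $X\geq2$,
\[
\#\bigl\{z=x+y\omega\in G\cap\OO:\ 0<x\leq X,\ |y|\leq X^\eta,\ z\notin H(X^7)\bigr\}\ll X^{1-\eta}.
\]
\end{theorem}

\subsection{From the strip to the whole group}
For real $t$, let $E(t)=\exp(t\sqrt\Delta)$, computed in the algebra $K\otimes\R$. Every $z\in G$ has the form $N(z)^{1/2}E(t)$, and we call any such $t$ an \emph{angle} of $z$. Angles add under multiplication and change sign under conjugation.

For small $t$, write $E(t)=\xi(t)(1+s(t)\omega)$ with $\xi(t)$ and $s(t)$ real. These functions are analytic, with $\xi(0)=1$, $s(0)=0$, and $s'(0)=2$. Fix $t_0>0$ such that
\[
\tfrac12\leq\xi(t)\leq2\quad\text{and}\quad1\leq s'(t)\leq3\qquad\text{for }|t|\leq4t_0.
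\]

We now describe how to round an angle to an element of $G$. Let $V$ be a large integer. The reduced fractions with denominator at most $V$ divide $\R$ into \emph{arcs} $I=[l/q,\,l'/q')$, where $l'q-lq'=1$ and $q+q'>V$. Such an arc has length $|I|=1/(qq')\leq1/V$. The elements $q+l\omega$ and $q'+l'\omega$ form a basis of $\OO$, in which $1$ has coprime coordinates. Each of the finitely many primitive pairs of residues modulo $M$ lifts to a pair of coprime positive integers. So we may choose coprime positive integers $e,f=O(1)$ such that
\[
v_I:=e(q+l\omega)+f(q'+l'\omega)\equiv1\pmod{M\OO}.
\]
If $v_I=x+y\omega$, then $(x,y)=1$, we have $0<x\ll V$, and $y/x$ lies in the interior of $I$. In particular, $v_I$ determines $I$.

For $|t|\leq3t_0$, set $v(t)=v_I$, where $I$ is the arc containing $s(t)$. Then $v(t)\in G\cap\OO$, we have $N(v(t))\ll V^2$, and $v(t)$ has an angle within $|I|$ of $t$. The next lemma says that rounding nearly always respects multiplication. Set $\gamma=\eta/2$.

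\begin{lemma}\label{Transport}
Let $\mu\in G\cap\OO$ have norm at most $V^{2\gamma}$ and an angle $\alpha$ with $|\alpha|\leq t_0$. Then
\[
\frac{v(t+\alpha)}{\mu\,v(t)}\in H(V^{21})
\]
for all $t\in[-2t_0,2t_0]$ outside a set of measure $O(V^{-\gamma})$, uniformly in $\mu$.
\end{lemma}
\begin{proof}
Call an arc \emph{long} if its length exceeds $V^{\gamma-2}$. One endpoint of any arc has denominator greater than $V/2$. For a long arc, the other endpoint has denominator $q<2V^{1-\gamma}$, and the length is at most $2/(qV)$. A bounded interval contains $O(q)$ fractions with denominator $q$, so the long arcs meeting it have total length $O(V^{-\gamma})$. Since $s'\geq1$, we may discard all $t$ for which $s(t)$ or $s(t+\alpha)$ lies in a long arc.

For the remaining $t$, consider
\[
z=v(t+\alpha)\,\overline{\mu\,v(t)}\in G\cap\OO.
\]
We have $N(z)^{1/2}\ll V^{2+\gamma}$, and $z$ has an angle of absolute value at most $2V^{\gamma-2}$. Hence $z=x+y\omega$ with $0<x\ll V^{2+\gamma}$ and $|y|\ll V^{2\gamma}=V^\eta$. So $z$ lies in the range of Theorem \ref{Strip} for some $X\asymp V^{2+\gamma}$ independent of $t$ and $\mu$. The quotient in the lemma equals $z/N(\mu v(t))$. By Lemma \ref{Scalar}, it lies in $H(V^{21})$ whenever $z\in H(X^7)$.

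By Theorem \ref{Strip}, only $O(V^{2-3\gamma})$ values of $z$ lie outside $H(X^7)$. Fix one of them. The ideal $v(t)\OO_K$ divides $z\OO_K$, so the divisor bound leaves $O(V^\gamma)$ possibilities for it. Only finitely many units have the form $E(t')$ with $|t'|\leq8t_0$, so each of these ideals has $O(1)$ generators with an angle in $[-4t_0,4t_0]$. Finally, each value of $v(t)$ confines $t$ to a set of measure at most $V^{\gamma-2}$. The total measure of the exceptional $t$ is therefore
\[
\ll V^{2-3\gamma}\cdot V^{\gamma}\cdot V^{\gamma-2}=V^{-\gamma}.\qedhere
\]
\end{proof}

We next show that any small angle is very well approximated by a short sum of angles of elements that we can already represent.

\begin{lemma}\label{Angles}
For all large $j$ there is an element $\mu_j\in G\cap\OO$, with an angle $\beta_j$, such that
\[
N(\mu_j)\ll j^4,\qquad|\beta_j|\asymp j^{-2},\qquad\mu_j,\bar\mu_j\in H(j^7).
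\]
Moreover, for each fixed integer $D\geq1$ and all large $J$, every $\alpha\in[-t_0,t_0]$ can be written as
\[
\alpha=\sum_{J\leq j<J+D}c_j\beta_j+O_D(J^{-D-1})\qquad\text{with integers }c_j\ll_D J^2.
\]
\end{lemma}
\begin{proof}
Set $w_j=1+Mj\bar\omega$, so that $\omega w_j=a(cMj)+\omega$. Define
\[
\mu_j=w_{j+1}\bar w_j=N(w_j)\cdot\frac{acM(j+1)+\omega}{acMj+\omega}.
\]
The integer $N(w_j)\ll j^2$ is positive, congruent to $1$ modulo $M$, and free of inert primes. It follows that $\mu_j\in G\cap\OO$ for large $j$. By Lemma \ref{Scalar}, both $\mu_j$ and $\bar\mu_j=N(w_j)N(w_{j+1})/\mu_j$ lie in $H(j^7)$.

The element $acMj+\omega$ is a positive multiple of $E(\theta(j))$, where $\theta(j)=s^{-1}(1/(acMj))$. So we may take $\beta_j=\theta(j+1)-\theta(j)$. For large $j$, the function $\theta(j)$ is a convergent power series in $1/j$ with leading term $1/(2acMj)$. Hence its $i$th forward difference $\delta_i$ at $J$ satisfies $|\delta_i|\asymp_i J^{-i-1}$. The case $i=1$ gives the size of $\beta_j$.

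Now reduce $\alpha$ successively modulo $\delta_1,\delta_2,\ldots,\delta_D$. The first quotient is $O(J^2)$, each later quotient is $O_D(J)$, and the final remainder is $O_D(J^{-D-1})$. Each $\delta_i$ is an integer combination of $\beta_J,\ldots,\beta_{J+i-1}$ with coefficients $O_D(1)$, which completes the proof.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{Field} from Theorem \ref{Strip}]
Suppose first that $z\in G\cap\OO$ has an angle $\alpha$ with $|\alpha|\leq t_0/2$. We claim that
\begin{equation}\label{claim}
z\in H(V^{21})\qquad\text{whenever }V\geq V_0\text{ and }V^{2\gamma}\geq N(z),
\end{equation}
where $V_0$ depends only on $F$.

Apply Lemma \ref{Angles} with $J=\lfloor V^{\gamma/3}\rfloor$ and $D=\lceil9/\gamma\rceil$. We obtain $m\ll V^{2\gamma/3}$ elements $\lambda_1,\ldots,\lambda_m$, each equal to some $\mu_j$ or $\bar\mu_j$, whose angles sum to $\alpha+O(V^{-3})$. Each $\lambda_i$ has norm at most $V^{2\gamma}$ and lies in $H(V^{21})$.

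Let $S_i$ be the sum of the first $i$ angles. We may order the $\lambda_i$ so that $|S_i|\leq t_0$ for all $i$. Indeed, while angles of both signs remain, we add a positive one if the current sum is negative and a negative one otherwise. After that, the sums move monotonically to $S_m$.

By $m+1$ applications of Lemma \ref{Transport}, the quotients
\[
\frac{v(t+\alpha)}{z\,v(t)}\qquad\text{and}\qquad\frac{v(t+S_i)}{\lambda_i\,v(t+S_{i-1})}\quad(1\leq i\leq m)
\]
all lie in $H(V^{21})$ for $t\in[-t_0,t_0]$ outside a set of measure $O(V^{-\gamma/3})$. Also, only $O(V^2)$ arcs are involved and $S_m=\alpha+O(V^{-3})$. Hence $v(t+S_m)=v(t+\alpha)$ outside a set of measure $O(V^{-1})$. If $V_0$ is large enough, some $t$ avoids both exceptional sets. For this $t$, working modulo $H(V^{21})$, we have
\[
z\,v(t)\equiv v(t+\alpha)=v(t+S_m)\equiv\lambda_1\cdots\lambda_m\,v(t)\equiv v(t).
\]
This proves \eqref{claim}.

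Next let $z=x+y\omega$ be any element of $G\cap\OO$, and set $Z=2(|x|+|y|)$. Since $N(z)\geq1$, the element $z$ has an angle of size $O(\log Z)$. Fix $j$ with $0<|\beta_j|\leq t_0/2$. Multiplying $z$ by $O(\log Z)$ copies of $\mu_j$ or of $\bar\mu_j$, we obtain an element of $G\cap\OO$ with norm $Z^{O(1)}$ and with an angle in $[-t_0/2,t_0/2]$. By \eqref{claim} we conclude that $z\in H(Z^{O(1)})$, as required.

Finally, let $z\in G$ be arbitrary, and let $d$ be the least positive integer with $dz\in\OO$. Then $(d,M)=1$. An inert prime dividing $d$ would divide $N(dz)$, and hence both coordinates of $dz$, contradicting the minimality of $d$. So $d$ is a product of split primes. Now $d^{\varphi(M)}z\in G\cap\OO$, where $\varphi$ is Euler's function, and $d^{\varphi(M)}$ is covered by Lemma \ref{Scalar}. The theorem follows.
\end{proof}

\subsection{Almost all elements of the strip}
It remains to prove Theorem \ref{Strip}. Lemma \ref{Divisor} handles an element $x+y\bar\omega$ if its norm has a suitable prime factor congruent to $x$ modulo $ay$, which is a rare event. We use \eqref{product} to replace the element by many equivalent ones, so that this event is very likely to occur for one of them. The next lemma shows that there are enough replacements. It is an elementary counterpart of Beardon's theorem \cite{Bea68} that a nonelementary Fuchsian group with a parabolic element has exponent of convergence greater than $1/2$.

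By a \emph{word} we mean a tuple $(h_1,\ldots,h_{2j})$ of positive integers. Given a word, define
\[
(e_{-1},f_{-1})=(0,1),\qquad(e_0,f_0)=(1,0),\qquad(e_i,f_i)=(e_{i-2},f_{i-2})+Mh_i\,(e_{i-1},f_{i-1}).
\]
Modulo $M$, the pair $(e_i,f_i)$ is $(1,0)$ for even $i$ and $(0,1)$ for odd $i$. The sums $e_i+f_i$ are nondecreasing. The fraction $e_{2j}/f_{2j}$ is reduced, and its continued fraction is $[Mh_1;Mh_2,\ldots,Mh_{2j}]$. So distinct words give distinct fractions.

\begin{lemma}\label{Words}
There are constants $1<\sigma\leq2$ and $0<\kappa<1$, depending only on $M$, with the following property. For all large $U$ there is a set $\mathcal W$ of words, each satisfying $e_{2j}+f_{2j}\leq U$, such that
\[
\sum_{\mathcal W}(e_{2j}+f_{2j})^{-\sigma}\gg U^\kappa.
\]
\end{lemma}
\begin{proof}
Since the harmonic series diverges, we can choose first $B$ and then $\sigma\in(1,2]$ such that $\sum_{h=1}^{B}(Mh+1)^{-\sigma}\geq2$. Let $j$ be the largest integer with $(MB+1)^{2j}\leq U$, and set $\mathcal W=\{1,\ldots,B\}^{2j}$. The recurrence gives $e_{2j}+f_{2j}\leq\prod_i(Mh_i+1)\leq U$. Hence the sum is at least $2^{2j}\gg U^\kappa$, where $\kappa=\log2/\log(MB+1)$.
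\end{proof}

\begin{proof}[Proof of Theorem \ref{Strip}]
We may assume that $X$ is large. With $L$ as in Theorem \ref{Linnik} and $\sigma,\kappa$ as in Lemma \ref{Words}, set
\[
U=X^{1/(10L)},\qquad Q=X^{1/4},\qquad\eta=\frac{\kappa}{70L}.
\]
Then $X^\eta\leq U$ and $U^\kappa=X^{7\eta}$. Let $\mathcal W$ be the set given by Lemma \ref{Words}.

\smallskip
\emph{Step 1: Division into families.}
The elements with $y=0$ lie in $H(X^7)$ by Lemma \ref{Scalar}, and only $O(X^{1/2+\eta})$ elements have $x\leq2X^{1/2}$. Since $\omega=b-\bar\omega$, every other element under consideration equals $w$ or $\bar w$, where
\[
w=g(x_0+y_0\bar\omega)\in G,\qquad(x_0,y_0)=1,\qquad X^{1/2}\leq gx_0\leq X,\qquad gy_0\leq X^\eta,
\]
and $g,x_0,y_0$ are positive integers. If $w\in H(X^3)$, then $\bar w=N(w)/w\in H(X^7)$ by Lemma \ref{Scalar}. So it suffices to count the $w$ that lie outside $H(X^3)$.

Because $w\in G$, we have $gx_0\equiv1\pmod M$ and $M\mid y_0$, and $g$ is a product of split primes. We sort the elements $w$ into $O(X^{3\eta})$ families according to $g$, $y_0$, and the class of $x_0$ modulo $ay_0$. Fix a family, and let $x_0^*$ be one value of $x_0$ occurring in it. Since $(x_0^*,ay_0)=1$, there are integers $x_{-1}^*$ and $y_{-1}$ with
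\[
x_0^*y_{-1}-x_{-1}^*y_0=1,\qquad a\mid x_{-1}^*,\qquad0<y_{-1}\leq ay_0.
\]
Each member of the family has $x_0=x_0^*+ay_0\tau$ for an integer $\tau$ with $|\tau|\leq X$. Set $x_{-1}=x_{-1}^*+ay_{-1}\tau$. Then $x_0y_{-1}-x_{-1}y_0=1$, we have $a\mid x_{-1}$, and $0\leq x_{-1}\leq ax_0$.

\smallskip
\emph{Step 2: Equivalent elements.}
Given a word in $\mathcal W$, define for $-1\leq i\leq2j$
\[
(x_i,y_i)=e_i(x_0,y_0)+f_i(x_{-1},y_{-1}),\qquad
z_i=\begin{cases}x_i+y_i\bar\omega&\text{if $i$ is even},\\x_i+y_i\omega&\text{if $i$ is odd}.\end{cases}
\]
We have $0\leq x_i\leq aUX$ and $0<y_i\leq aU^2$. If $i$ is even and $i'=i\pm1$, the recurrence shows that $x_iy_{i'}-x_{i'}y_i=1$ and $a\mid x_{i'}$. By \eqref{product}, each product of two consecutive $z_i$ has the form $an+\omega$ with $0\leq n\ll U^2X^2$. Therefore
\begin{equation}\label{chain}
\frac{z_{2j}}{z_0}=\prod_{i=1}^{j}\frac{z_{2i-1}z_{2i}}{z_{2i-2}z_{2i-1}}\in H(X^3).
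\end{equation}

Write $\tilde x=x_{2j}$ and $\tilde y=y_{2j}$. Then $\tilde x=\tilde x^*+a\tilde y\tau$, where $\tilde x^*$ and $\tilde y$ depend on the family and the word but not on $\tau$. We have $\tilde x\equiv x_0\pmod M$, $M\mid\tilde y$, and $(\tilde x,\tilde y)=1$. In particular, $\tilde x^*$ is prime to $a\tilde y$.

\smallskip
\emph{Step 3: A sufficient condition.}
Say that a prime $p$ \emph{belongs} to the word if
\[
U^2<p\leq Q\qquad\text{and}\qquad p\equiv\tilde x^*\pmod{a\tilde y}.
\]
Such a prime does not divide $a\tilde y$, and it satisfies $gp\equiv1\pmod M$. The Jacobi symbol $(\Delta/gp)$ is therefore $1$, so $p$ is split. For each split prime $p$, fix a root $\rho_p$ of $F$ modulo $p$. We claim that $w\in H(X^3)$ if, for some word and some prime $p$ belonging to it,
\begin{equation}\label{event}
\tau\equiv\rho_p-\tilde x^*(a\tilde y)^{-1}\pmod p.
\end{equation}

To see this, set $n=(\tilde x-p)/(a\tilde y)$, which is an integer. We have $n\geq0$ because $\tilde x\geq x_0\geq X^{1/2-\eta}\geq Q$, and $n\leq X$ because $\tilde x/\tilde y\leq x_0/y_0$. By \eqref{event} we have $n\equiv\rho_p\pmod p$, so $p\mid F(n)$. Since $z_{2j}=p+\tilde y(an+\bar\omega)$, Lemma \ref{Divisor} gives $z_{2j}/p\in H(X^3)$. Lemma \ref{Scalar} gives $gp\in H(X^3)$. Together with \eqref{chain}, these show that
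\[
w=gz_0=gp\cdot\frac{z_{2j}}{p}\cdot\frac{z_0}{z_{2j}}\in H(X^3).
\]

\smallskip
\emph{Step 4: Sieving.}
Let $\nu(p)$ be the number of words in $\mathcal W$ to which $p$ belongs. The corresponding residue classes \eqref{event} are distinct. Indeed, suppose that two distinct words have final pairs $(e,f)$ and $(e',f')$. The determinant of their vectors $(\tilde x^*,\tilde y)$ is $ef'-e'f$, which is nonzero and has absolute value at most $U^2<p$. By Step 3, the values of $\tau$ for which $w\notin H(X^3)$ miss $\nu(p)$ classes modulo each prime $p\leq Q$.

For a word with final pair $(e,f)$, the modulus $q=a\tilde y$ satisfies
\[
q\leq a^2y_0(e+f)\leq a^2U^2,
\]
so that $q^L\leq Q$. By Theorem \ref{Linnik}, there are $\gg Q/(q^\sigma\log Q)$ primes $p\leq Q$ with $p\equiv\tilde x^*\pmod q$. Those with $p\leq U^2$ are a negligible proportion, since $U^6\log Q=o(Q)$. Hence Lemma \ref{Words} gives
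\[
\sum_{p\leq Q}\frac{\nu(p)}{p}\geq\frac1Q\sum_{p\leq Q}\nu(p)\gg\frac{1}{y_0^2\log X}\sum_{\mathcal W}(e+f)^{-\sigma}\gg\frac{X^{5\eta}}{\log X}.
\]
By Theorem \ref{Sieve}, the family contains $O(X^{1-5\eta}\log X)$ elements outside $H(X^3)$. Summing over the $O(X^{3\eta})$ families gives $O(X^{1-2\eta}\log X)$ exceptions, which proves the theorem.
\end{proof}

\end{document}
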